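\documentclass[a4paper]{amsart}
\usepackage{fullpage,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Situation}[Theorem]{Situation}
\DeclareMathOperator{\Shv}{Shv}\DeclareMathOperator{\Isoc}{Isoc}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\act}{act}\DeclareMathOperator{\colim}{colim}
\newcommand{\tG}{\widetilde G}\newcommand{\tM}{\widetilde M}
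\newcommand{\bS}{\bar S}\newcommand{\bM}{\bar M}
\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}\newcommand{\cD}{\mathcal D}
\newcommand{\sV}{\mathsf V}\newcommand{\sL}{\mathsf L}
\newcommand{\fa}{\mathfrak a}\newcommand{\ff}{\mathfrak f}
\newcommand{\Mod}{\mathbf M}\newcommand{\Z}{\mathbb Z}
\newcommand{\mon}{\mathbf 1_{\mathrm{mon}}}

\title{Reduction to depth zero for Hecke categories and sheaves on isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study sheaves of arbitrary depth on the stack of $G$-isocrystals, where $G$ is a quasi-split tamely ramified group over a local field whose residue characteristic is odd and prime to the order of the Weyl group. We prove that this category is the product, over wild inertia parameters, of the depth-zero categories of twisted Levi subgroups. Dat and Fintzen proved such a reduction for representations and observed that the categorical local Langlands conjecture predicts it for sheaves. As consequences, Zhu's categorical local Langlands equivalence extends to components of arbitrarily large depth, and the whole category is the same in equal and mixed characteristic. The proof identifies the Hecke category of a geometric Yu type with an affine Hecke category, compatibly with Frobenius.
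\end{abstract}
\maketitle

\section{Introduction}
Affine Hecke categories do not see the characteristic of the local field. Bando \cite{Ban} proved this for split groups, Yun--Zhu \cite{YZ} for tamely ramified groups and monodromic sheaves, and Bartling--\c{C}ilo\u{g}lu \cite{BCi} for motives. A principal use of these comparisons is the categorical local Langlands correspondence. Zhu \cite{Zhu} computes the depth-zero part of the local Langlands category $\Shv(\Isoc_G)$ as the trace of Frobenius on an affine Hecke category. For unramified $G$ he then identifies it with ind-coherent sheaves on the stack of tame parameters.

All of this takes place in depth zero, which accounts for one wild inertia parameter among infinitely many. For representations of a single group $G(F)$, the other parameters are understood. Adler--Fintzen--Mishra--Ohara \cite{AFMO} and Dat--Fintzen \cite{DF} reduce them to depth zero for twisted Levi subgroups. Dat and Fintzen point out in \cite[\S1]{DF} that the categorical conjecture would imply the same reduction for $\Shv(\Isoc_G)$, and they raise the question of its behavior on Newton strata.

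In this paper we prove that reduction unconditionally. It is not a consequence of the result for representations. The category $\Shv(\Isoc_G)$ is glued from the representations of infinitely many groups $G_b(F)$, and the gluing functors come from the geometry of the loop group at deep level.

Let $F$ be a non-archimedean local field of odd residue characteristic $p$. Let $G$ be a quasi-split tamely ramified connected reductive $F$-group, and assume that $p$ does not divide the order of its absolute Weyl group. Let $\Phi(G)$ be the set of conjugacy classes of homomorphisms $\phi\colon P_F\to\widehat G$ from wild inertia that extend to $L$-parameters. The centralizer of $\phi$ is a Levi subgroup of $\widehat G$. It is dual to a quasi-split tamely ramified group $G_\phi$, which we realize as a twisted Levi subgroup of $G$.

We use $\overline{\mathbb Q}_\ell$-coefficients. For $b\in B(G)$, sheaves on the Newton stratum $i_b\colon\Isoc_{G,b}\to\Isoc_G$ form the derived category $\Rep(G_b(F))$. Let $\Rep(G_b(F))_\phi$ be the product of the Dat--Fintzen factors whose parameter becomes $\phi$ under $\widehat G_b\subset\widehat G$. Let $\Shv(\Isoc_G)_\phi$ consist of the sheaves $A$ with $i_b^!A\in\Rep(G_b(F))_\phi$ for all $b$. The trivial parameter $\phi=1$ gives Zhu's depth-zero category.

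\begin{Theorem}\label{main}
\begin{enumerate}
\item[(a)] We have $\Shv(\Isoc_G)=\prod_{\phi\in\Phi(G)}\Shv(\Isoc_G)_\phi$.
\item[(b)] For every $\phi\in\Phi(G)$ there is an equivalence of stable $\infty$-categories
\[
\mathcal I_\phi\colon\Shv(\Isoc_{G_\phi})_1\xrightarrow{\ \sim\ }\Shv(\Isoc_G)_\phi .
\]
\item[(c)] If $b\in B(G_\phi)$ has image $b'\in B(G)$, then $\mathcal I_\phi$ carries $i_{b,!}\Rep(G_{\phi,b}(F))_1$ into $i_{b',!}\Rep(G_{b'}(F))_\phi$.
\end{enumerate}
\end{Theorem}

Let $\Par_{G,\phi}$ be the open and closed substack of $L$-parameters whose restriction to $P_F$ is $\phi$.

\begin{Corollary}[Categorical local Langlands in positive depth]\label{cor:llc}
If $G_\phi$ is unramified, there is an equivalence
\[
\Shv(\Isoc_G)_\phi\simeq\operatorname{IndCoh}(\Par_{G,\phi}).
\]
In general, depth-zero equivalences for the groups $G_\phi$ give an equivalence $\Shv(\Isoc_G)\simeq\operatorname{IndCoh}(\Par_G)$.
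\end{Corollary}

Suppose that $F$ is $p$-adic with residue field $\mathbb F_q$. The tame Galois groups of $F$ and $\mathbb F_q(\!(t)\!)$ are isomorphic, so $G$ determines a quasi-split group $G^\flat$ over $\mathbb F_q(\!(t)\!)$.

\begin{Corollary}[Equal and mixed characteristic in all depths]\label{cor:char}
There is an equivalence $\Shv(\Isoc_G)\simeq\Shv(\Isoc_{G^\flat})$.
\end{Corollary}

\begin{Remark}
The hypothesis on $p$ is the one under which Yu's types exhaust all representations \cite{Fin}. Theorem \ref{main} allows $G_\phi$ to be ramified; the restriction in Corollary \ref{cor:llc} comes from \cite{Zhu}. Our equivalences depend on choices, which in Corollary \ref{cor:char} include a bijection $\Phi(G)\simeq\Phi(G^\flat)$. We do not prove compatibility with Whittaker objects or with the spectral action of Fargues--Scholze.
\end{Remark}

\begin{Remark}
Helm--Solleveld--Xu \cite{HSX} embed certain Bernstein blocks of $G(F)$ into coherent sheaves on parameter stacks. Hecke categories of positive depth were studied in special cases by Kamgarpour--Schedler \cite{KS} and in \cite{BBMY}. Bezrukavnikov--Chan \cite{BCh} study generic parabolic induction of sheaves on parahoric subgroups.
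\end{Remark}

\subsection{Method of proof}
Put $M=G_\phi$. Yu's construction gives an open subgroup of the loop group $LG$ with a character sheaf, and hence a Hecke category. Theorem \ref{thm:hecke} identifies it with the monodromic affine Hecke category of $M$, compatibly with convolution and Frobenius. To prove this, we let each parahoric subgroup of $LM$ act through the geometric Weil representation \cite{GH,LL}, twisted by a quadratic character modeled on that of Fintzen--Kaletha--Spice \cite{FKS}. The result is a categorical analogue of the Heisenberg--Weil coefficient systems of \cite{DF}. We glue these actions by a variant of the theorem of Tao--Travkin \cite{TT,LNVY}. Equivariance under Frobenius and $\pi_0(LM)$ is obstructed by cohomology classes of degrees two and three. We show that they vanish by expressing them through equivariant Euler classes (Proposition \ref{prop:fixed}).

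We then take the trace of Frobenius, following Zhu. The flag variety of a Yu type is not ind-proper, and we replace properness by the equality of the two Fourier transforms, an idea used for unipotent groups by Boyarchenko--Drinfeld \cite{BD}. This embeds the trace into $\Shv(\Isoc_G)$ (Proposition \ref{prop:trace}). In Section \ref{sec:newton} we determine the image on Newton strata.

\subsection*{Notation}
Arithmetic:
\begin{itemize}
\item $F_n/F$ is the unramified extension of degree $n$, and $\breve F$ is the completed maximal unramified extension, with residue field $k$. All $k$-schemes are perfect.
\item The Frobenius $\sigma$ is an automorphism of the $k$-ind-scheme $LG$. We put $\tG=LG\rtimes\sigma^{\Z}$. The stack $\Isoc_G$ is the quotient of the coset $LG\sigma$ by $LG$-conjugation, with quotient map $\pi\colon LG\sigma\to\Isoc_G$.
\item Buildings are extended and taken over $\breve F$. Moy--Prasad groups $G_{z,r}$ are regarded as subgroups of $LG$.
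\end{itemize}
Cohomological:
\begin{itemize}
\item $\Lambda=\overline{\mathbb Q}_\ell$ with $\ell\ne p$, and $D(X)$ is the category of ind-constructible sheaves on a finitely presented scheme $X$. We write $A\approx B$ if $A$ is isomorphic to a shift of $B$.
\item $\Shv$ is the sheaf theory of \cite{Zhu}. Thus $\Shv(LG)$ is the colimit of the categories of sheaves of bounded support and finite level. By \cite[Theorem 1.2]{Zhu}, the functors $i_b^!$ are jointly conservative and have fully faithful left adjoints $i_{b,!}$.
\item A \emph{character sheaf} is a multiplicative local system of rank one. We write local systems like functions. The symbols $\psi$ and $\sgn$ denote an Artin--Schreier sheaf and the quadratic Kummer sheaf.
\item Convolution is defined by $!$-pushforward and written by juxtaposition.
\end{itemize}

\section{Recollections on Yu's types}
\subsection{Group actions on categories}
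Sheaves on a product are not generated by external products, so we let groups act on categories in families; compare \cite{GRV}. The functor $D$, with $*$-pullback and $!$-pushforward, is lax symmetric monoidal from correspondences of finitely presented schemes to presentable $\Lambda$-linear categories. Let $\mathbf K$ be its category of modules for Day convolution. An object $\mathcal E$ assigns a category $\mathcal E(X)$ to each test scheme $X$, and colimits are computed separately for each $X$.

A presheaf $Y$ on test schemes defines an object $[Y]$ with $[Y](X)=\colim_{Y'\to Y}D(Y'\times X)$. The functor $Y\mapsto[Y]$ is symmetric monoidal and left adjoint to $\mathcal E\mapsto\mathcal E(-)^{\simeq}$. Hence, for a presheaf of groups $H$, an algebra map $[H]\to\mathcal E$ is the same as a homomorphism from $H$ to the invertible objects of $\mathcal E(-)$. The identity of $[H]$ corresponds to $g\mapsto\delta_g$.

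A connected pro-unipotent subgroup $K\subset\tG$ with a character sheaf $\theta$ defines an \emph{idempotent} $e=\omega_K\otimes\theta$. Since $K$ is $\mathbb A^1$-contractible, the unit map $\delta_1\to e$ becomes an isomorphism after convolution with $e$. So $e$ projects any $[\tG]$-module onto a full subobject, that of $(K,\theta)$-equivariant objects. If $K$ is open, then $(e[\tG]e)(k)$ is the convolution category of two-sided equivariant sheaves in $\Shv(\tG)$.

Let $\cC=[\tG]$, regarded as a right module over itself. The endomorphism algebra of the right module $e\cC$ is $e[\tG]e$. We denote by $\Mod(H)$ the category of right $[\tG]$-modules with an action of $H$.

\begin{Lemma}\label{lem:rigid}
Assume that $K$ is open. Let $\rho,\rho'$ be actions of a connected algebraic group $H$ on $e\cC$, with $\rho(h)\approx\rho'(h)$ for all $h$ in a generating set of $H(k)$. Then $\rho'\simeq\lambda\otimes\rho$ for a unique character sheaf $\lambda$, by a unique isomorphism.
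\end{Lemma}
\begin{proof}
The hypothesis holds for all $h\in H(k)$. The invertible, hence constructible, family $\rho'\rho^{-1}$ is therefore supported on $H\times K$. It equals $\lambda\boxtimes e$ for an invertible $\lambda\in D(H)$. Such objects are central, so $\lambda$ is multiplicative. It is a local system in degree zero because $H$ is connected. Character sheaves on a connected group have no nontrivial automorphisms.
\end{proof}

\subsection{Yu's groups}
\begin{Situation}\label{sit}
Fix $\phi\in\Phi(G)$. In \cite[\S2]{DF}, Dat and Fintzen attach to $\phi$ pairs $(M,\vartheta)$, where $M$ is a twisted Levi subgroup and $\vartheta$ is the character of $M^{\mathrm{ab}}(F)_{0+}$ dual to $\phi$. These pairs are conjugate over a separable closure, hence over $\breve F$ by Steinberg's theorem. Conversely, a maximal torus $T\subset G$ and a character of $T(F)_{0+}$ determine a parameter and such a pair with $T\subset M$.

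As $G$ is quasi-split, every Galois-stable conjugacy class of embeddings of an $F$-torus as a maximal torus of $G$ contains an $F$-embedding \cite[Lemma 3.2.2]{Kal}. Applied to the minimal Levi subgroup of $G_\phi$, this gives a pair in which $M$ has a rational Borel subgroup. So we may and do take $M=G_\phi$.

A Howe factorization \cite[Proposition 3.6.7]{Kal} gives twisted Levi subgroups $M=G^0\subset\dots\subset G^d=G$, depths $0<r_1<\dots<r_d$, and a decomposition $\vartheta=\vartheta_1\cdots\vartheta_{d+1}$. Here $\vartheta_i$ is a character of the cocenter of $G^{i-1}$, which for $i\le d$ is $G^i$-generic of depth $r_i$. Put $s_i=r_i/2$. Let $V_i$ be the sum of the root spaces of $G^i$ outside $G^{i-1}$, and let $V=\bigoplus V_i$. For $z$ in the building of $M$, put
\[
K_z^+=M_{z,0+}G^1_{z,s_1+}\cdots G^d_{z,s_d+},\qquad
K_z^u=M_{z,0+}G^1_{z,s_1}\cdots G^d_{z,s_d},\qquad
K_z=M_{z,0}K_z^u .
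\]
The quotient $\sV_z=K_z^u/K_z^+=\bigoplus_iV_{i,z,s_i}/V_{i,z,s_i+}$ is a symplectic $k$-vector space.

Fix a maximal $\breve F$-split torus $S\subset M$ defined over $F$, and a $\sigma$-stable alcove $\fa$ in its apartment. Let $I=\bS\ltimes I^u$ be the Iwahori subgroup, where $\bS$ is the Teichm\"uller lift of the reduction of $S$. Let $N$ be the normalizer of $S$ in $\tM(k)$, and put $\Gamma=\pi_0(\tM)$. Let $\cP$ be the poset of sets $J$ of simple affine reflections that generate a finite group. Each $J\in\cP$ has a facet $\ff_J\subset\bar\fa$, a parahoric subgroup $P_J$, and a reductive quotient $\bM_J=P_J/P_J^+$.
\end{Situation}

The Lang torsor turns $\vartheta$ into a $\sigma$-invariant character sheaf $\theta$ on $M^{\mathrm{ab}}_{0+}$. This group is a $\sigma$-equivariant retract of $LM^{\mathrm{ab}}$: over a splitting field $\breve F(\varpi^{1/n})$, project away from the Teichm\"uller lifts and the powers of $\varpi^{1/n}$. So $\theta$ extends to $\tM$. \emph{From now on, for $g\in\tM$, the object $\delta_g$ of $[\tG]$ is twisted by $\theta(g)$.}

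Yu's characters and their Heisenberg extensions \cite[\S\S4, 11]{Yu} are given by an algebraic formula. Choose a maximal torus $T\subset M$ whose apartment contains $z$. Pass to a splitting field, extending $\theta$ by Galois averaging, and write an element of $K_z^u$ as $u^-mu^+$ with $m\in T$ and $u^\pm$ in opposite maximal unipotent subgroups. Then
\[
\theta(u^-mu^+)=\theta(m)\,\psi\bigl(\tfrac12\langle u^-,u^+\rangle\bigr)
\]
is a local system on $K_z^u$, independent of the choices. It satisfies $\theta(gg')=\theta(g)\theta(g')\psi(\frac12\langle g,g'\rangle)$. These local systems are compatible with $\tM$-conjugation and agree on overlaps as $z$ varies in an apartment. They are also compatible with passage to a Levi subgroup of $G$ containing $T$. We write $e_z^+$ for the idempotent of $(K_z^+,\theta)$.

When $z$ is rational over $F_n$, the trace function of $(K_z^+,\theta)$ is Yu's character, which we call a \emph{type} with parameter $\phi$. We use the following three results.
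\begin{enumerate}
\item[(Y1)] An element of $G(F_n)$ that intertwines this type lies in $K_zM(\breve F)K_z$ (\cite[Proposition 4.1, Theorem 9.4]{Yu}; see \cite{KY} for non-elliptic $M$).
\item[(Y2)] Types with distinct parameters do not intertwine. By Mackey's formula this is the orthogonality in \cite[\S1, Main result (Take 2), (i)]{DF}.
\item[(Y3)] For any tame group whose Weyl group has order prime to $p$, quasi-split or not, the category of smooth representations is the product over $\phi$ of the subcategories generated by the types with parameter $\phi$ \cite[\S1, Main result (Take 2), (iii)]{DF}.
\end{enumerate}

\subsection{The geometric Weil representation}
Let $R\subset K_z^u$ be a subgroup that maps with connected kernel onto a symplectic subspace $\sV\subset\sV_z$. On the preimage of a Lagrangian $\sL\subset\sV$, the sheaf $\theta$ is multiplicative. Let $e_\sL$ be its idempotent.

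\begin{Lemma}\label{lem:weil}
\begin{enumerate}
\item[(a)] We have $e_\sL e_{\sL'}e_{\sL''}\approx e_\sL e_{\sL''}$. For $v\in R$, the object $e_\sL\delta_ve_{\sL'}$ vanishes unless $v$ maps to $\sL+\sL'$.
\item[(b)] Let $Q\subset\tM$ normalize $R$ and act on $\sV$ through $\Sp(\sV)$, or through $\Sp(\sV)\rtimes\sigma^\Z$ if $\sigma$ normalizes $R$. Then $Q$ has an action $\rho$ on $e_\sL\cC$ with $\rho(g)\approx e_\sL\delta_ge_\sL$. On a connected subgroup stabilizing $\sL$, it equals $\sgn(\det\sL)\otimes\delta$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The vanishing holds because the two equivariance conditions disagree on $\sL\cap\sL'$. It follows that the sheaves on $R$ that are left $\sL$-equivariant and right $\sL'$-equivariant are the sums of shifts of $e_\sL e_{\sL'}$.

By \cite[Theorem 1]{LL} (see also \cite[Theorem 2.2.1]{GH}), there is an $\Sp(\sV)$-equivariant family $\mathcal F_{\sL,\sL'}$ of such sheaves over pairs of oriented Lagrangians, with $\mathcal F_{\sL,\sL}=e_\sL$ and $\mathcal F_{\sL,\sL'}\mathcal F_{\sL',\sL''}\simeq\mathcal F_{\sL,\sL''}$. Rescaling an orientation twists it by $\sgn$. Being invertible, $\mathcal F_{\sL,\sL'}$ is a shift of $e_\sL e_{\sL'}$, which proves (a).

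Consider pairs $(g,\mathcal F)$, where $\mathcal F$ is an invertible kernel from $g\sL$ to $\sL$, with product $(gg',\mathcal F\cdot g(\mathcal F'))$. They form a central extension of $\Sp(\sV)\rtimes\sigma^\Z$ by invertible sheaves. The section $g\mapsto\mathcal F_{\sL,g\sL}$ splits it over the connected group $\Sp(\sV)$. This splitting is unique, since $\Sp(\sV)$ has no nontrivial character sheaf. It is therefore normalized by any lift of $\sigma$, and extends to the semidirect product. Pull it back to $Q$ and send $(g,\mathcal F)$ to $\mathcal F\delta_g$.
\end{proof}

\subsection{Intertwining kernels}
We work in the apartment of $S$, and call its usual walls \emph{$M$-walls}. The points where $\sV_z$ has a nonzero $S$-weight form a locally finite union of hyperplanes, the \emph{$V$-walls}. A point $y$ on no wall is \emph{generic}. For generic $y$, the group $R_0=K_y^u\cap LZ_G(S)$ surjects onto $\sV_y$. Neither $R_0$ nor this quotient, which we denote by $\sV_0$, depends on $y$.

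A \emph{label} is a pair $\tau=(y,\sL)$ of a generic point and a Lagrangian in $\sV_0$. Let $K_\tau\subset K_y^u$ be the preimage of $\sL$. Its idempotent is $e_\tau=e_y^+e_\sL=e_\sL e_y^+$, with $e_\sL$ formed in $R_0$.

For $J\in\cP$, let $\Omega_J$ be the set of $z$ in the open star of $\ff_J$ for which some $z'\in\ff_J$ satisfies $|a(z-z')|<s_1$ for all roots $a$ of $(M,S)$. This set is open, convex and stable under $N\cap P_J$. For $z\in\Omega_J$ we have $M_{z,s_1}\subset P_J^+\subset M_{z,0+}$. So we may replace $M_{z,0+}$ by $P_J^+$ in the definitions above without changing $\sV_z$. For labels in $\Omega_J$, this gives idempotents $e_{J,\tau}$. If $y$ is close to $z\in\ff_J$, then $e_{J,\tau}$ is the idempotent of an $S$-stable Lagrangian in $\sV_z$.

\begin{Lemma}\label{lem:paths}
Let $\tau,\tau',\tau''$ be labels with points $y,y',y''$.
\begin{enumerate}
\item[(a)] If no wall separates $y'$ from both $y$ and $y''$, then the unit map $e_y^+e_{y''}^+\to e_y^+e_{y'}^+e_{y''}^+$ is an isomorphism.
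\item[(b)] If no $M$-wall separates $y'$ from both $y$ and $y''$, then $e_\tau e_{\tau'}e_{\tau''}\approx e_\tau e_{\tau''}$.
\item[(c)] If the three points lie in $\Omega_J$, then $e_{J,\tau}e_{J,\tau'}e_{J,\tau''}\approx e_{J,\tau}e_{J,\tau''}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The group $K_{y'}^+$ is the product, in any order, of its intersections with $Z_G(S)$ and with the unipotent subgroups attached to the rays of $S$-weights \cite[6.4.48]{BT}. The first factor does not depend on $y'$. The factor of a ray $a$ is a monotone function of $a(y')$ that changes only at walls. In (a), every factor therefore lies in $K_y^+$ or in $K_{y''}^+$. Put the factors of the first kind on the left. Their idempotents are absorbed by $e_y^+$, and the others by $e_{y''}^+$.

For (b), Lemma \ref{lem:weil}(a) takes care of the factors $e_\sL$, so it suffices to treat the $e^+$. First let $y'$ and $y''$ lie in adjacent chambers. If their common wall does not separate $y'$ from $y$, apply (a). Otherwise it is not an $M$-wall, and (a) gives $e_y^+e_{y'}^+=e_y^+e_{y''}^+e_{y'}^+$. Let $z$ be a general point of the common face. Then $K_{y'}^+$ and $K_{y''}^+$ correspond to Lagrangians in the part of $\sV_z$ of nonzero weight. Hence $e_{y''}^+e_{y'}^+e_{y''}^+\approx e_{y''}^+$, and the claim follows.

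In general, let $y_1$ be the first step of a minimal gallery from $y'$ to $y''$. By (a) and the adjacent case,
\[
e_y^+e_{y'}^+e_{y''}^+=e_y^+e_{y'}^+e_{y_1}^+e_{y''}^+\approx e_y^+e_{y_1}^+e_{y''}^+ .
\]
The triple $(y,y_1,y'')$ again satisfies the hypothesis, so we conclude by induction. The proof of (c) is the same, since $\Omega_J$ is convex and the groups now change only at $V$-walls.
\end{proof}

Fix a label with point $y\in\fa$. Write $K$ for its group and $e$ for its idempotent.

\begin{Lemma}\label{lem:support}
Two-sided $(K,\theta)$-equivariant sheaves on $\tG$ are supported on the strata $\bS KnK$ with $n\in N$. The functor $Y\mapsto Ye\delta_ne$ identifies $D(\bS)$ with the equivariant sheaves on such a stratum. If $e'$ is attached to another parameter, then $e'[LG]e=0$.
\end{Lemma}
\begin{proof}
The $K$-double cosets in a stratum are permuted simply transitively by $\bS$. The stabilizer $K\cap nKn^{-1}$ is connected by the product decomposition, and the two character sheaves agree on it. This gives the description of a stratum.

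Let $g\in LG(k)$ satisfy $e\delta_ge\ne0$. By density we may take $g\in G(F_m)$. The ratio of the two character sheaves on $K_y^+\cap gK_y^+g^{-1}$ has finite order and is trivial on the identity component. Its trace function is therefore $1$ once $m$ is sufficiently divisible, and then $g$ intertwines the type. The same argument with (Y2) proves the last assertion. By (Y1) and the Bruhat decomposition of $M$, we may assume that $g=vn$ with $v\in R_0$ and $n\in N$. Then
\[
e\delta_ge=e_y^+(e_\sL\delta_ve_{n\sL})e_{ny}^+\delta_n ,
\]
and Lemma \ref{lem:weil}(a) gives $g\in KnK$.

Finally, Lemma \ref{lem:paths}(b) shows that $e\delta_\sigma e$ is invertible and that $e\delta_ne\cdot e\delta_\sigma e\approx e\delta_{n\sigma}e$. So the objects $Ye\delta_ne$ generate the equivariant sheaves on every coset $LG\sigma^j$, which gives the support assertion there.
\end{proof}

\section{Hecke categories}
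\subsection{Coefficient systems}
For $J\subset J'$, taking $P_J^+$-invariants defines a functor $\Mod(\bM_{J'})\to\Mod(\bM_J)$. The stabilizer $Q$ of $\fa$ in $\tM$ acts on this diagram by conjugation. Its subgroup $I$ acts by inner automorphisms, so the action descends to $Q/I=\Gamma$. A \emph{coefficient system} is a homotopy $\Gamma$-fixed object $X=(X_J)$ of $\lim_{J}\Mod(\bM_J)$. In particular, $Q$ acts on $X_\emptyset$. Let $e_M$ be the idempotent of $I^u$ with trivial character in $[\tM]$.

The next statement is a version for modules of the theorem of Tao--Travkin \cite{TT}; see also \cite{LNVY}. We prove it in the form we need.

\begin{Proposition}\label{prop:glue}
For every coefficient system $X$, the algebra $e_M[\tM]e_M$ acts on $X_\emptyset$. This action extends the given actions of $Q$ and of the algebras $e_M[P_J]e_M$ on $X_\emptyset=e_MX_J$.
\end{Proposition}
\begin{proof}
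Let $H$ be the neutral component of $LM$. Taking invariants gives a $\Gamma$-equivariant functor $\Mod(H)\to\lim_J\Mod(\bM_J)$. Its left adjoint sends $X$ to
\[
\mathbb X=\colim_{J\in\cP}\,[H]\otimes_{[P_J]}X_J .
\]
Hence $\mathbb X$ is an object of $\Mod(H)^\Gamma=\Mod(\tM)$. It suffices to show that the unit $X_\emptyset\to e_M\mathbb X$ is an equivalence.

For a finite nonempty Bruhat ideal $\Sigma$ in the affine Weyl group, put $F_\Sigma(J)=e_M[I\Sigma P_J]\otimes_{[P_J]}X_J$. Then $e_M\mathbb X=\colim_\Sigma\colim_\cP F_\Sigma$. The diagram $F_{\{1\}}$ is constant with value $X_\emptyset$, and $\cP$ is contractible. So it remains to show that $\colim_\cP F_\Sigma$ does not change when we pass to $\Sigma'=\Sigma\smallsetminus\{w\}$, for a maximal element $w\ne1$.

Let $\cP_1\subset\cP$ consist of the $J$ that meet the right descent set of $w$. It is closed upwards. It is contractible, since it retracts onto the nonempty subsets of the descent set, which itself belongs to $\cP$. For $J\in\cP_1$ we have $F_{\Sigma'}(J)=F_\Sigma(J)$. We claim that
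\begin{equation}\label{eq:pushout}
F'(J):=F_{\Sigma'}(J)\sqcup_{F_{\Sigma'}(\emptyset)}F_\Sigma(\emptyset)\longrightarrow F_\Sigma(J)
\quad\text{is an equivalence for }J\notin\cP_1 .
\end{equation}
Granting this, we obtain
\[
\colim_\cP F_\Sigma=\colim_\cP F'\sqcup_{\colim_{\cP_1}F'}\colim_{\cP_1}F_\Sigma
=\colim_\cP F_{\Sigma'}\sqcup_{\colim_{\cP_1}F_{\Sigma'}}\colim_{\cP_1}F_\Sigma=\colim_\cP F_{\Sigma'},
\]
where the second equality uses that both posets are contractible.

Relative tensor products preserve pushouts. So in proving \eqref{eq:pushout} we may replace $X_J$ by $[\bM_J]$ and evaluate on a test scheme, which we omit from the notation. Then $F_\Sigma(J)$ consists of left $I^u$-equivariant sheaves on $I\Sigma P_J/P_J^+$. Similarly, $F_\Sigma(\emptyset)$ consists of left $I^u$-equivariant sheaves on $I\Sigma I\times^I\bM_J$ that are also $I^u$-equivariant on the left of the second factor. The functor $f$ between them is pushforward along the proper multiplication map.

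Let $j$ be the inclusion of the open part indexed by $w$, and $i$ that of its complement. As $w$ is minimal in its coset, multiplication is an isomorphism over the open part. The second equivariance is automatic there, because $w^{-1}I^uw\cap I$ and $I^u$ have the same image in $\bM_J$. Hence $f$ and its right adjoint $f^R$ commute with $i_*$ and identify the two functors $j_*$.

We must show that $(f^R,i^!)$ is an equivalence from $F_\Sigma(J)$ to the fiber product formed with right adjoints. Its left adjoint is $(A,B)\mapsto fA\sqcup_{fi_*i^!A}i_*B$. By the previous paragraph, the counit is an isomorphism on the images of $i_*$ and $j_*$, hence everywhere. Every object of the fiber product is an extension of objects coming from these two images. This proves \eqref{eq:pushout}.
\end{proof}

\subsection{The Heisenberg--Weil system}
Let $Z\subset S$ be the maximal $\breve F$-split central torus of $M$. Write $V=V'\oplus V''$, where $V'=V^Z$ and $V''$ is the sum of the other $Z$-weight spaces, and likewise $\sV_z=\sV_z'\oplus\sV_z''$. For $z$ in the apartment, put
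\[
\mathsf O_z=V'_{z,0}/V'_{z,0+},\qquad
\mathsf Y_z=\bigoplus_i\bigoplus_{0<t<s_i}V'_{i,z,t}/V'_{i,z,t+}.
\]
By the hypothesis on $p$, the normalized Killing form is nondegenerate on $\mathsf O_z$. A subgroup of $LM$ that fixes $z$ modulo $X_*(Z)_{\mathbb R}$ acts on both spaces. It carries a character sheaf $\varepsilon_z$, the product of $\sgn(\det\mathsf Y_z)$ and the sheaf defined by the Pin cover of the orthogonal group of $\mathsf O_z$. If $\sigma$ fixes $z$, both double covers are defined over the residue field of $F$, so $\varepsilon_z$ extends to the semidirect product with $\sigma^\Z$.

For a self-dual representation $E$ of $\bS$, let $h(E)\in X^*(S)/2$ be the sum, with multiplicities, of one weight from each pair $\pm a$ of nonzero weights. The restriction of $\varepsilon_z$ to $\bS$ is $\sgn(h(\mathsf O_z)+\det\mathsf Y_z)$. Put
\begin{equation}\label{eq:chi}
\chi=h(\mathsf O_z)+\det\mathsf Y_z+h(\sV_z')\in X^*(S)/2 .
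\end{equation}
This class does not depend on $z$. Indeed, when we move from $z$ to a nearby generic point, $\mathsf Y$ gains one weight from each nonzero pair in $\mathsf O_z$ and $\sV_z'$, and the other two terms become zero. In particular, $\chi$ is $N$-invariant.

By Lemma \ref{lem:paths}(c), the kernels $e_{J,\tau}e_{J,\tau'}$ define equivalences $u_{\tau\tau'}\colon e_{J,\tau'}\cC\to e_{J,\tau}\cC$, which compose correctly up to shift.

\begin{Definition}
A \emph{marking} of $X\in\Mod(\bM_J)$ is an equivalence of right modules $X\simeq e_{J,\tau}\cC$, for a label $\tau$ in $\fa\cap\Omega_J$, such that the resulting action $\rho$ of $P_J$ satisfies:
\begin{enumerate}
\item[(i)] $\rho(g)\approx e_{J,\tau}\delta_ge_{J,\tau}$ for $g\in I(k)$ and for $g\in N\cap P_J$;
\item[(ii)] $\rho|_{\bS}\simeq\sgn(\chi)\otimes\delta$.
\end{enumerate}
We identify markings that differ by an isomorphism, a shift, or one of the $u_{\tau\tau'}$. Let $\cG_J$ be the $\infty$-groupoid of marked objects.
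\end{Definition}

The conditions are preserved by $u_{\tau\tau'}$. For $I$ and $\bS$ this holds because they normalize both idempotents. For $n\in N\cap P_J$ it follows from Lemma \ref{lem:paths}(c), applied to the labels $\tau,\tau',n\tau',n\tau$.

\begin{Lemma}\label{lem:marked}
The groupoids $\cG_J$ form a $\Gamma$-equivariant diagram over $J\mapsto\Mod(\bM_J)$. Each is nonempty and connected, with loop space the group $\Pic(\Lambda)$ of graded lines. Consequently, $\lim_J\cG_J\simeq\cG_\emptyset$.
\end{Lemma}
\begin{proof}
Choose $z\in\ff_J$ and a label in $\fa$ close to $z$, and let $\sL\subset\sV_z$ be the corresponding Lagrangian. The $Z$-weight spaces that are positive on a general cocharacter of $Z$ span a $P_J$-stable Lagrangian $\sL''\subset\sV_z''$. Twist the action of $P_J$ in Lemma \ref{lem:weil}(b) by $\varepsilon_z\otimes\sgn(\det\sL'')$. It is trivial on $P_J^+$ and satisfies (i). Modulo $2$ we have $\det\sL=h(\sV_z')+\det\sL''$, so (ii) follows from \eqref{eq:chi}. Thus $\cG_J$ is nonempty.

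By Lemma \ref{lem:rigid}, two actions that satisfy (i) differ by a character sheaf on $\bM_J$. A character sheaf on $\bM_J$, or on a Borel subgroup, is trivial on the root subgroups, since it is invariant under conjugation by $\bS$. It is therefore determined by its restriction to $\bS$. So the action is determined by (i) and (ii), up to a unique isomorphism. This gives the description of $\cG_J$.

The same argument shows that $\rho$ agrees with $\delta$ on $I^u$. For $J\subset J'$, the $P_J^+$-invariants of $e_{J',\tau}\cC$ are therefore $e_{J,\tau}\cC$, and they inherit a marking; note that $\fa\cap\Omega_{J'}\subset\Omega_J$. An element $n\in N\cap Q$ transports markings through $\delta_n\colon e_{J,\tau}\cC\simeq e_{nJ,n\tau}\cC$. For $n\in I$ this agrees with transport through $\rho(n)$, by (i). The markings of an object form a set, so no further coherence is required. The transition maps commute with $\Pic(\Lambda)$ and are therefore equivalences. The last assertion follows since $\cP$ is contractible.
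\end{proof}

\subsection{Equivariance}
\begin{Proposition}\label{prop:fixed}
The group $\Gamma$ has a homotopy fixed point in $\cG_\emptyset$. Hence there is a coefficient system of marked objects.
\end{Proposition}
\begin{proof}
\emph{Step 1: an equivariant family of marked objects.}
Let $x\in\fa$ be a $\sigma$-fixed point above the barycenter of the reduced alcove. The group $Q$ preserves $\Xi=x+X_*(Z)_{\mathbb R}$. The group $R=K_\xi^u\cap LZ_G(Z)$ and its quotient $\sV_\xi'$ do not depend on $\xi\in\Xi$, so $Q$ normalizes $R$. A label at $x+\eta$, with $\eta$ small, defines an $S$-stable Lagrangian $\sL'\subset\sV_x'$. Let $Q$ act on $X'=e_{\sL'}\cC$ by Lemma \ref{lem:weil}(b), twisted by $\varepsilon_x$. Then $I^u$ acts trivially and $\bS$ acts by $\sgn(\chi)\otimes\delta$. Thus $X'$ is a $\Gamma$-fixed object of $\Mod(\bS)$.

Let $\Xi^\circ$ be the set of $\xi\in\Xi$ with $\sV_\xi''=0$. It is the complement of a locally finite hyperplane arrangement. For $\xi\in\Xi^\circ$, the full subobject $X_\xi=e_\xi^+X'$ is marked, by a label near $\xi$ in the direction $\eta$. The group $\Gamma$ permutes these subobjects. It respects their markings, because $n\in N\cap Q$ acts by a shift of $e_{\sL'}\delta_ne_{\sL'}$.

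Inclusion followed by projection gives equivalences $u_{\xi\xi'}\colon X_{\xi'}\to X_\xi$ in $\cG_\emptyset$. The units of the projections give $\bS$-equivariant natural transformations
\[
\mu(\xi,\xi',\xi'')\colon u_{\xi\xi''}\longrightarrow u_{\xi\xi'}u_{\xi'\xi''}.
\]
They come from adjunctions inside $X'$, so they are associative and $\Gamma$-equivariant. They need not be invertible.

\emph{Step 2: the transformations $\mu$ are Euler classes.}
By Lemma \ref{lem:marked}, we have $u_{\xi\xi'}u_{\xi'\xi''}=u_{\xi\xi''}\otimes\mathcal L(\xi,\xi',\xi'')$ for a graded line $\mathcal L$. The equivariant endomorphisms of an equivalence are $H^*(B\bS)$, so $\mu$ is an element of degree zero in $H^*(B\bS)\otimes\mathcal L$. We restrict it to the polynomial ring $H^*(B\bar Z)$, where $\bar Z\subset\bS$ is the reduction of $Z$.

At a general point $z$ of a hyperplane of the arrangement, the $Z$-weights of $\sV_z''$ span a line $\lambda\subset H^2(B\bar Z)$. Call $\lambda$ the direction of the hyperplane and $\frac12\dim\sV_z''$ its multiplicity. Let $w_\lambda(\xi,\xi')$ count, with multiplicity, the hyperplanes of direction $\lambda$ that separate $\xi$ from $\xi'$. Then
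\[
c_\lambda(\xi,\xi',\xi'')=\tfrac12\bigl(w_\lambda(\xi,\xi')+w_\lambda(\xi',\xi'')-w_\lambda(\xi,\xi'')\bigr)
\]
counts those that separate $\xi'$ from both other points. We claim that $\mu$ maps $\mathcal L^{-1}$ isomorphically onto the line $\prod_\lambda\lambda^{c_\lambda}\subset H^*(B\bar Z)$.

If all $c_\lambda$ vanish, this is Lemma \ref{lem:paths}(a). Next let $\xi=\xi''$, with $\xi'$ in an adjacent chamber. Then $\mu$ is the unit map $e_{\sL_1}\to e_{\sL_1}e_{\sL_2}e_{\sL_1}$ for two $S$-stable Lagrangians in $\sV_z$. Put $E=\sL_2/(\sL_1\cap\sL_2)$. By the vanishing in Lemma \ref{lem:weil}(a), the target is $e_{\sL_1}$ tensored with the stalk of $\omega_E$ at $0$, and $\mu$ is the stalk of $\delta_0\to\omega_E$. This is the Euler class of $E$, the product of its weights. As $E$ is a Lagrangian in $\sV_z''$, the claim holds.

Both $\mu$ and $c_\lambda$ are $2$-cocycles. So if the claim holds for three faces of a quadruple, it holds for the fourth. For adjacent $\xi',\xi''$ whose common hyperplane separates $\xi'$ from $\xi$, apply this to $(\xi,\xi'',\xi',\xi'')$. For arbitrary $\xi',\xi''$, apply it to $(\xi,\xi',\zeta,\xi'')$ with $\zeta$ on a minimal gallery between them, and use induction on the length of the gallery. This proves the claim.

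\emph{Step 3: normalization.}
Put $w=\sum w_\lambda$ and $c=\sum c_\lambda$, and regard each $\lambda$ as a line in degree zero. Step 2 gives isomorphisms
\[
\mathcal L\simeq\textstyle\bigl(\bigotimes_\lambda\lambda^{-c_\lambda}\bigr)[2c].
\]
They are associative and $\Gamma$-equivariant, because $\mu$ is and $H^*(B\bar Z)$ is a domain. Since $Z$ is central in $M$, the group $\Gamma$ acts on the family of lines $\lambda$ through the infinite cyclic group $\sigma^\Z$. As $\Lambda$ is algebraically closed, there is an equivariant family of square roots $\lambda^{1/2}$. Put
\[
u'_{\xi\xi'}=u_{\xi\xi'}\otimes\textstyle\bigl(\bigotimes_\lambda(\lambda^{1/2})^{w_\lambda(\xi,\xi')}\bigr)[-w(\xi,\xi')].
\]
We obtain $\Gamma$-equivariant isomorphisms $u'_{\xi\xi'}u'_{\xi'\xi''}\simeq u'_{\xi\xi''}$. They are associative. No Koszul sign occurs, since comparing the two bracketings moves only the even shifts $[2c]$ past other shifts. These data form a $\Gamma$-equivariant map from the contractible groupoid with objects $\Xi^\circ$ to the $2$-groupoid $\cG_\emptyset$, that is, a homotopy fixed point. Lemma \ref{lem:marked} extends it to a coefficient system.
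\end{proof}

\subsection{Comparison of the Hecke categories}
We recall the monodromic formalism of \cite{BY} and \cite[\S4]{Zhu}. The character sheaves on $\bS$ generate a localizing ideal in $D(\bS)$. It has its own unit $\mon$, which also generates it. A sheaf on a space with an $\bS$-action is \emph{monodromic} if $\mon$ acts on it as the identity. For monodromic sheaves, $!$- and $*$-convolution over $\bS$ agree up to shift.

Let $\widetilde\cH_\phi=\bigoplus_{j\in\Z}\cH_\phi^j$ be the category of two-sided $(K,\theta)$-equivariant monodromic sheaves on $\tG=\coprod_jLG\sigma^j$. By Lemma \ref{lem:support}, left and right monodromicity agree, and the objects $Ye\delta_ne$, with $Y$ a character sheaf on $\bS$, are compact generators. The object $\mon e$ is a quasi-unit, so $\widetilde\cH_\phi$ is a monoidal category \cite[\S5.4.3]{HA}.

Define $\widetilde\cH_M$ in the same way from $\tM$ and $I^u$. Then $\cH_M^0$ is the monodromic affine Hecke category of $M$, and $\cH_M^1$ is its Frobenius bimodule. The standard objects $\Delta_n=\mon e_M\delta_ne_M$ are invertible and generate $\widetilde\cH_M$ as a localizing subcategory.

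\begin{Theorem}\label{thm:hecke}
There is a graded monoidal equivalence $\iota\colon\widetilde\cH_M\simeq\widetilde\cH_\phi$ such that
\begin{equation}\label{eq:iota}
\iota(Ye_M\delta_ne_M)\approx(Y\otimes\sgn\chi)\,e\delta_ne
\end{equation}
for all monodromic $Y\in D(\bS)$ and all $n\in N$.
\end{Theorem}
\begin{proof}
Take the coefficient system of Proposition \ref{prop:fixed}, and use the marking to identify $X_\emptyset$ with $e\cC$. Proposition \ref{prop:glue} gives an algebra map $\iota\colon e_M[\tM]e_M\to e[\tG]e$. By the definition of markings, \eqref{eq:iota} holds when $n$ stabilizes $\fa$ or lifts a simple reflection. A reduced expression writes a general $e_M\delta_ne_M$ as a product of such objects. The corresponding gallery crosses each $M$-wall at most once, so Lemma \ref{lem:paths}(b) gives \eqref{eq:iota} in general. Hence $\iota$ restricts to a graded monoidal functor $\widetilde\cH_M\to\widetilde\cH_\phi$ that carries compact generators to compact generators.

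It remains to show that $\iota$ is an isomorphism on $\Hom(A,Y\Delta_n)$. Since $\Delta_n$ is invertible, we may take $n=1$. We may then take $A=Y'\Delta_{n'}$. If $n'\in I$, both sides are computed in $D(\bS)$ and agree. Otherwise both sides vanish. Indeed, by \eqref{eq:iota} the object $\iota A$ is extended by zero from $\bS Kn'K$. This stratum does not meet the closed subgroup $\bS K$, because $\bS K\cap\tM=I$.
\end{proof}

\section{The trace of Frobenius}
The \v{C}ech nerve of $\pi$ is the cyclic bar construction $LG\sigma\times LG^\bullet$. Its first two faces are $m_0(g_0,g_1)=g_0g_1$ and $m_1(g_0,g_1)=g_1g_0$. Every face is isomorphic to a projection with fiber $LG$. So the $!$-pullback along a face has a left adjoint, and these left adjoints satisfy base change along the other faces by the K\"unneth formula. By descent and \cite[Corollary 4.7.4.18]{HA},
\begin{equation}\label{eq:bar}
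\Shv(\Isoc_G)=\colim_{\Delta_{\mathrm{inj}}^{\mathrm{op}}}\Shv(LG\sigma\times LG^\bullet),\qquad \pi^!\pi_!=m_{1,!}m_0^!.
\end{equation}
Write $\cH^j=\cH_\phi^j$. The trace $\Tr(\cH^0,\cH^1)$ is the colimit of the cyclic bar construction $\cH^1\otimes(\cH^0)^{\otimes\bullet}$, and this colimit may be taken over face maps alone. External products therefore give a functor
\[
T_\phi\colon\Tr(\cH^0,\cH^1)\longrightarrow\Shv(\Isoc_G).
\]
Its composite with $\tr\colon\cH^1\to\Tr(\cH^0,\cH^1)$ is the restriction $\Ch$ of $\pi_!$. Let $\cD_\phi$ be the localizing subcategory generated by the image of $\Ch$.

For an open pro-unipotent subgroup with a character sheaf, let $\Av_*$ be the continuous right adjoint to the inclusion of left equivariant sheaves. On $LG\sigma\times LG$, we apply it on the left of $g_1$. The next lemma takes the place of properness.

\begin{Lemma}\label{lem:clean}
Let $C\in\Shv(LG\sigma\times LG)$ be $(K,\theta)$-equivariant and monodromic on the left of $g_0$ and on the right of $g_1$. For any $\Av_*$ as above, $\Av_*C=0$ implies $\Av_*m_{1,!}C=0$.
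\end{Lemma}
\begin{proof}
The map $m_1$ is the quotient by the action $g\cdot(g_0,g_1)=(gg_0,g_1g^{-1})$. Since $LG/G_{y,0}$ is ind-proper, it suffices to show that $\Av_*$ kills the $!$-average of $C$ under $G_{y,0}$ for this action. We average along a chain of subgroups starting at $K$, under which $C$ is already equivariant.

The average under $\bS K$ lies in the localizing subcategory generated by $C$, because $\omega_{\bS}$ lies in the one generated by $\mon$. So it is killed by $\Av_*$. For each later step $H'\subset H$, we show that the $!$- and $*$-averages over $H/H'$ agree up to shift. This suffices, as $*$-averages commute with $\Av_*$.

Suppose that $U\subset K$ is connected and normal in $H$, and has a vector group quotient $E$ such that
\begin{equation}\label{eq:orbit}
\theta(g^{-1}vg)=\theta(v)\,\psi(\langle o(g),v\rangle)\qquad(g\in H,\ v\in U)
\end{equation}
for a \emph{finite} morphism $o\colon H/H'\to E^*$. Let $B$ be $H'$-equivariant, and $(U,\theta)$-equivariant on the left of $g_0$. Push the family of translates of $B$ forward along $o$. The result is $U$-equivariant for the family $\theta(v)\psi(\langle\lambda,v\rangle)$, where $\lambda\in E^*$. Since $U$ acts freely, it is locally the product of this local system and a sheaf on the quotient by $U$. Its pushforward along $E^*$ is thus a Fourier transform, whose $!$- and $*$-versions agree \cite[Th\'eor\`eme 1.3.1.1]{Lau}.

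We now exhibit such a group $U$ for each step. These groups decrease along the chain, and $(U,\theta)$ is normalized by $H'$. So the equivariance needed at one step survives the earlier steps.

For the step $\bS K\subset K_y$, take $U=K$ and $E=\sL$. Then $o$ is the isomorphism $\sV_y/\sL\simeq\sL^*$. Next put
\[
H_{i,t}=G^{i-1}_{y,0}\,G^i_{y,t}\,G^{i+1}_{y,s_{i+1}}\cdots G^d_{y,s_d}\qquad(1\le i\le d,\ 0\le t\le s_i).
\]
We have $H_{1,s_1}=K_y$, $H_{i,0}=H_{i+1,s_{i+1}}$ and $H_{d,0}=G_{y,0}$. The remaining steps are the finitely many strict inclusions $H_{i,t+}\subset H_{i,t}$ with $t<s_i$. In the notation of \cite[\S2]{Yu}, take
\[
U=(G^{i-1},G^i)_{y,(r_i,\,r_i-t)}\cdot\prod_{j>i}(G^{j-1},G^j)_{y,(r_j,\,s_j+)} .
\]
On $U$, the factors of $\theta$ coming from $\vartheta_j$ are trivial for $j<i$ and $H_{i,t}$-invariant for $j>i$. The factor coming from $\vartheta_i$ is $\psi\circ X$, for a generic element $X$ of depth $-r_i$ in the dual Lie algebra.

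If $t>0$, then \eqref{eq:orbit} holds with $E=V_{i,y,r_i-t}/V_{i,y,(r_i-t)+}$. The map $o\colon V_{i,y,t}/V_{i,y,t+}\to E^*$ comes from the pairing $X([-,-])$, which is perfect by genericity.

If $t=0$, then \eqref{eq:orbit} holds with $E=G^i_{y,r_i}/G^i_{y,r_i+}$ and $o(g)=g\bar X-\bar X$, where $\bar X$ is the reduction of $X$. Let $\mathsf G'\subset\mathsf G$ be the reductive quotients of $G^{i-1}\subset G^i$ at $y$ over a tame splitting field. The $\mathsf G$-orbit of $\bar X$ is closed, since a maximal torus fixes $\bar X$. By genericity, $\mathsf G'$ has finite index in the stabilizer. So the orbit map on $\mathsf G/\mathsf G'$ is finite. The reductive quotients over $\breve F$ are the identity components of the fixed groups of a cyclic group $\Theta$ of order prime to $p$. A comparison of tangent spaces shows that all $(\mathsf G^\Theta)^\circ$-orbits on $(\mathsf G/\mathsf G')^\Theta$ are open, hence closed. Thus $H_{i,0}/H_{i,0+}\to\mathsf G/\mathsf G'$ is finite, and so is $o$.
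\end{proof}

\begin{Proposition}\label{prop:trace}
The functor $\Ch$ has the continuous right adjoint $\Av_*\pi^!$, where $\Av_*$ is formed with $(K,\theta)$. The functor $T_\phi$ is an equivalence onto $\cD_\phi$. The categories $\cD_\phi$ are mutually orthogonal.
\end{Proposition}
\begin{proof}
For $A\in\Shv(\Isoc_G)$, the sheaf $\Av_*\pi^!A$ is left equivariant, and it is equivariant under conjugation by $\bS K$. Hence it is also right equivariant. It is the colimit of its $!$-restrictions to bounded closed subsets, on which we can test monodromicity stratum by stratum. On each stratum of Lemma \ref{lem:support} in $LG\sigma$, conjugation by $\bS$ acts through a Lang isogeny of $\bS$. So the sheaf is monodromic and lies in $\cH^1$. This proves the first assertion.

The bimodule functor $\act\colon\cH^1\otimes\cH^0\to\cH^1$ preserves compact objects, so its right adjoint $\act^R$ is continuous. By Theorem \ref{thm:hecke}, the category $\cH^0$ is generated by invertible objects, so $\act^R$ is again a bimodule functor. Applying $\Tr(\cH^0,-)$ to this adjunction turns $\act$ into $\tr$. Thus $\tr$ has a continuous right adjoint, and $\tr^R\tr=m_{1,!}\act^R$.

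The external product embeds $\cH^1\otimes\cH^0$ fully faithfully into $\Shv(LG\sigma\times LG)$. By Lemma \ref{lem:support}, its image consists of the sheaves that are equivariant on all four sides and monodromic on one side of each variable. For $A\in\cH^1$, the sheaf $\Av_*m_0^!A$ has these properties, so it equals $\act^RA$. By \eqref{eq:bar}, the map $\tr^R\tr A\to\Ch^R\Ch A$ induced by $T_\phi$ is therefore the natural map
\[
m_{1,!}\Av_*m_0^!A\longrightarrow\Av_*m_{1,!}m_0^!A .
\]
Lemma \ref{lem:clean}, applied to the cone of $\Av_*m_0^!A\to m_0^!A$, shows that it is an isomorphism. So $T_\phi$ is fully faithful on a set of compact generators and sends them to compact objects. This proves the second assertion.

Let $\Av_*'$ belong to a different parameter. Then $\Av_*'m_0^!A=0$ by Lemma \ref{lem:support}. Hence $\Av_*'\pi^!\Ch A=0$ by Lemma \ref{lem:clean} and \eqref{eq:bar}, which is the third assertion.
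\end{proof}

\section{Compatibility with the Newton stratification}\label{sec:newton}
Let $\beta=b\sigma$ have Newton cocharacter $\nu$, and put $G_\nu=Z_G(\nu)$. Conjugation by $\beta$ is the Frobenius of the form $G_b$ of $G_\nu$. We call a point $z$ of the building of $G_\nu$ \emph{straight} if $\beta z=z\pm\nu$, the sign being fixed by the conventions for the building. Every $F$-rational point of the reduced building of $G_b$ has a straight lift. Indeed, on the fiber above it, $\beta$ acts as the translation by $\pm\nu$ composed with an affine map of finite order.

The following lemma is the usual argument for fundamental alcoves \cite{GHKR}.

\begin{Lemma}\label{lem:straight}
Let $b\in M(\breve F)$, and let $z$ be a straight point in the building of $M\cap G_\nu$. Let $H$ be $K_z^+$ or $K_z$. In the second case, assume that $z$ lies on no $M$-wall transverse to $\nu$. Put $H^0=H\cap LG_\nu$. There are a retraction $\mathrm{pr}\colon H\to H^0$ and a morphism $\gamma\colon H\to H$ with
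\[
g\beta=\gamma(g)\,\mathrm{pr}(g)\beta\,\gamma(g)^{-1}.
\]
If $H=K_z^+$, then $\mathrm{pr}^*\theta\simeq\theta$. In both cases, $H\beta H$ maps to the Newton stratum of $b$.
\end{Lemma}
\begin{proof}
Filter $H$ by the normal subgroups $H_t=H\cap G_{z,t}$. There is an Iwahori decomposition $H=H^>H^0H^<$ with respect to $\nu$, whose outer factors lie in $H_{0+}$. The element $\beta$ normalizes $H^0$. Since $z$ is straight, we can name the outer factors so that
\[
\beta H_t^>\beta^{-1}\subset H_{t+}^>,\qquad\beta^{-1}H_t^<\beta\subset H_{t+}^< .
\]
Let $g=g^>g^0g^<$ lie in $H^0H_t$, with $t>0$. Then $g\beta$ is conjugate to $g_1\beta$, where $g_1=(\beta^{-1}g^<\beta)g^>g^0$. In turn $g_1\beta$ is conjugate to $g_2\beta$, where $g_2=g_1^0g_1^<(\beta g_1^>\beta^{-1})$ lies in $H^0H_{t+}$. The conjugating elements lie in $H_t$ and depend algebraically on $g$. Iterating and passing to the limit gives $\mathrm{pr}$ and $\gamma$. Each step preserves $\theta$, which is trivial on $H^>$ and $H^<$. The last assertion follows from Lang's theorem for the connected group $H^0$.
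\end{proof}

\begin{Lemma}\label{lem:detect}
If $A\in\Shv(\Isoc_G)$ is right orthogonal to $\cD_\phi$, then for every $b\in B(G)$ the component of $i_b^!A$ in $\Rep(G_b(F))_\phi$ vanishes.
\end{Lemma}
\begin{proof}
Let $\cN\subset\Shv(LG)$ be the localizing subcategory of those $B$ with $\Hom(\pi_!(BC),A)=0$ for all $C\in\Shv(LG\sigma)$. It contains $e$, since $\Av_*\pi^!A=0$. If $W,W'$ are families of sheaves over a variety and $\int$ denotes $!$-pushforward along that variety, the cyclic symmetry of $\pi_!$ gives
\begin{equation}\label{eq:cyclic}
\pi_!\Bigl(\bigl(\textstyle\int WBW'\bigr)C\Bigr)\simeq\pi_!\Bigl(B\textstyle\int W'CW\Bigr).
\end{equation}
So $\cN$ is stable under $B\mapsto\int WBW'$.

We claim that $\cN$ contains all $G(\breve F)$-conjugates of all $e_z^+$. We may assume that $z\in\ff_J$. For a label $\tau$ in $\fa$ close to $z$, we have $e_\tau\approx e_\tau ee_\tau\in\cN$. The action of Lemma \ref{lem:marked} is an algebra map $[\bM_J]\to e_{J,\tau}[\tG]e_{J,\tau}$. It sends the idempotent of the maximal unipotent subgroup $I^u/P_J^+$ to $e_\tau$. The average of the conjugates of this idempotent over the flag variety is a shift of the Springer sheaf. It is a colimit of shifts of the average over $\bM_J$, and it contains a shift of $\delta_1$ as a summand. Hence $e_{J,\tau}\in\cN$. Averaging the conjugates of this Lagrangian idempotent over $\sV_z$ gives a shift of $e_z^+$. This proves the claim.

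Suppose that the component in the statement is nonzero. By (Y3), some cohomology group of $i_b^!A$ contains a type of $G_b(F)$ whose parameter maps to $\phi$. This type comes from a maximal torus $T\subset G_b$, a character $\vartheta$ of $T(F)_{0+}$, and a point in the apartment of $T$. As in Situation \ref{sit}, $T$ admits an $F$-embedding into $G$, which is $G(\breve F)$-conjugate to the given embedding by Steinberg's theorem. After conjugating $\beta$, we may thus assume that $T\subset G$ is defined over $F$ and that $b\in T(\breve F)$.

Now $(T,\vartheta)$ determines a pair for $G$ with parameter $\phi$. It is $G(\breve F)$-conjugate to the pair fixed in Situation \ref{sit}, so its idempotents $e_z^+$ lie in $\cN$. Lemma \ref{lem:straight} applies to it as well, since quasi-splitness of $M$ was not used there. Choose a straight lift $z$ of our point, and put $H=K_z^+$. The trace function of $(H^0,\theta)$ for the Frobenius $\beta$ is the given type.

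Representations of a profinite group are semisimple. So a shift of $\omega\otimes\theta$ is a direct summand of the $!$-restriction of $\pi^!A$ to $H^0\beta$. By Lemma \ref{lem:straight}, the same holds on $H\beta$. Therefore $\Hom(\pi_!(e_z^+\delta_\beta),A)\neq0$, contradicting $e_z^+\in\cN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{lem:detect} and (Y3), an object right orthogonal to every $\cD_\phi$ is zero. The $\cD_\phi$ are generated by compact objects and are mutually orthogonal, so $\Shv(\Isoc_G)=\prod_\phi\cD_\phi$. Applying Lemma \ref{lem:detect} to all parameters other than $\phi$ gives $\cD_\phi\subset\Shv(\Isoc_G)_\phi$. Conversely, the other components of an object of $\Shv(\Isoc_G)_\phi$ are killed by every $i_b^!$, and therefore vanish. Thus $\cD_\phi=\Shv(\Isoc_G)_\phi$, which proves (a).

All of this applies to $M$ with the trivial parameter, where it recovers Zhu's computation of the trace. Theorem \ref{thm:hecke} and Proposition \ref{prop:trace} now give (b):
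\[
\mathcal I_\phi\colon\Shv(\Isoc_M)_1\simeq\Tr(\cH_M^0,\cH_M^1)\simeq\Tr(\cH_\phi^0,\cH_\phi^1)\simeq\Shv(\Isoc_G)_\phi .
\]
By construction, $\mathcal I_\phi\circ\Ch\simeq\Ch\circ\iota$.

For (c), let $b\in M(\breve F)$. Let $z$ run through the straight points for $M$, each moved along $\nu$ so that it lies on no transverse $M$-wall. Put $B_z=\pi_!(\omega_{M_{z,0+}}\delta_\beta)\in\Shv(\Isoc_M)$. By Lemma \ref{lem:straight} for $M$, this object is left orthogonal to the kernel of $i_b^!$, so it lies in the image of $i_{b,!}$. By the last paragraph of the proof of Lemma \ref{lem:detect}, the $B_z$ detect every nonzero complex of depth-zero representations of $M_b(F)$.

After conjugation we may assume that $z\in\ff_J$. The argument with the Springer sheaf and \eqref{eq:cyclic} places $B_z$ in the localizing subcategory generated by the objects $\Ch(Ye_M\delta_ne_M)$ with $n\in N\cap P_J\beta P_J$. In particular $B_z$ has depth zero, and the $B_z$ generate $i_{b,!}\Rep(M_b(F))_1$.

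Let $\tau$ be a label in $\fa$ close to $z$. By \eqref{eq:iota}, Lemma \ref{lem:paths}(b) and cyclic symmetry, $\mathcal I_\phi$ sends $\Ch(Ye_M\delta_ne_M)$ to a shift of $\pi_!((Y\otimes\sgn\chi)e_\tau\delta_ne_\tau)$. This is a $!$-pushforward from $K_znK_z=K_z\beta K_z$. By Lemma \ref{lem:straight} it lies in the image of $i_{b',!}$, which proves (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:llc}]
The parameter $\phi$ has an extension to the Weil group that preserves a pinning of its centralizer. Multiplication by this extension gives $\Par_{G_\phi,1}\simeq\Par_{G,\phi}$; see \cite{DHKM} and \cite[\S1]{DF}. For unramified $M$, Zhu's theorem \cite[\S1.2]{Zhu} is an equivalence $\Shv(\Isoc_M)_1\simeq\operatorname{IndCoh}(\Par_{M,1})$. Here we fix $\sqrt q\in\Lambda$ to pass from the $C$-group to the $L$-group. Both assertions now follow from Theorem \ref{main}.
\end{proof}

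\begin{proof}[Proof of Corollary \ref{cor:char}]
We first treat depth zero, for a quasi-split tame group $M$. The Hecke categories are compared in \cite{YZ}, and the compatibility with Frobenius that we need can be seen as follows. The Pappas--Zhu group schemes over $\mathcal O_{\breve F}[u]$ identify the groups $\bM_J$, with their parabolic subgroups, for $M$ and $M^\flat$. The two Iwahori--Weyl groups have common representatives over $\mathcal O_{\breve F}[u^{\pm1}]$, compatibly with $\sigma$; see \cite{PZ} and \cite[Theorem 2.4, Lemma 2.6]{BCi}. So the $\Gamma$-equivariant diagram defining coefficient systems is the same for both groups.

The parahoric invariants of $[\tM^\flat]$ thus form a coefficient system for $M$. Proposition \ref{prop:glue} and the proof of Theorem \ref{thm:hecke}, with $\tM^\flat$ in place of $\tG$, give $\widetilde\cH_M\simeq\widetilde\cH_{M^\flat}$. Taking traces, we obtain $\Shv(\Isoc_M)_1\simeq\Shv(\Isoc_{M^\flat})_1$.

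By Theorem \ref{main}, it remains to show that the number of $\phi$ with $G_\phi\simeq M$ is the same over both fields. This number is zero unless $M$ is a twisted Levi subgroup of $G$. By the embedding of tori in Situation \ref{sit}, that condition depends only on the root data with their tame Galois actions. If $M=G$ is semisimple, the number is one.

In the remaining cases $M^{\mathrm{ab}}$ is a nontrivial torus, and we claim that the number is countably infinite. A character $\vartheta$ of $M^{\mathrm{ab}}(F)_{0+}$ gives a parameter with group $M$ when it is nontrivial on $\mathrm{Nm}_{E/F}\,\alpha^\vee(E^\times_{0+})$ for every root $\alpha$ outside $M$, where $E$ is a splitting field. These finitely many subgroups are infinite. Their annihilators therefore have infinite index in the countable group of characters. By Neumann's lemma, the complement of the union of the annihilators is infinite. Each parameter arises from only finitely many $\vartheta$, because the Weyl group is finite. This proves the claim.
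\end{proof}

\end{document}
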